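\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.6cm]{geometry}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\edge}{\Xi_{\mathrm{edge}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Op}{Op}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hypo}[thm]{Hypothesis}
\numberwithin{equation}{section}
\title[Eigenvalue statistics at the pseudospectral boundary]{Universal eigenvalue statistics at the pseudospectral boundary of non-selfadjoint operators under random perturbations}
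\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We consider a non-selfadjoint $h$-pseudodifferential operator on $\R^n$, perturbed by a polynomially small random matrix whose entries are independent, complex, and have three moments. We determine the local eigenvalue statistics at the boundary of the pseudospectrum, near any boundary point of the range of the symbol which is of finite type and admits an exterior disc. In every dimension $n\geq2$ they converge, as $h\to0$, to the edge statistics of the complex Ginibre ensemble. The limit depends neither on the operator, nor on the type, nor on the law of the entries, and the edge is a level curve of the Hilbert--Schmidt norm of the resolvent.

Dimension one is different. For Hager's operator, where the problem was posed by Vogel, the eigenvalues at the boundary converge to a randomly shifted lattice.
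\end{abstract}
\maketitle

\section{Introduction}

A tiny perturbation can move the spectrum of a non-normal operator $A$ a long way. The region which it can reach under perturbations of norm less than $\eta$ is the pseudospectrum
\[
\sigma_\eta(A)=\sigma(A)\cup\{z\notin\sigma(A);\ \|(A-z)^{-1}\|>1/\eta\},
\]
see \cite{TE}. For semiclassical operators, M.~Hager and J.~Sj\"ostrand \cite{Ha,HS,Sj09} showed that a random perturbation spreads the eigenvalues over the interior of this set according to a Weyl law. In dimension one the microscopic structure of the interior is understood as well. M.~Vogel \cite{Vo17} computed the $2$-point correlation for Hager's model operator. S.~Nonnenmacher and M.~Vogel \cite{NV} then expressed all local statistics, for general operators and laws, in terms of Gaussian analytic functions.

These results stay away from the boundary of the pseudospectrum. For a dissipative operator, that is where the least damped eigenvalues lie. Vogel \cite{Vo14} found the mean density there for Hager's operator and showed that the Weyl law fails. In \cite{Vo17} he posed the correlations at the boundary as an open problem. To our knowledge they have not been determined for any semiclassical operator. In this paper we determine them for Hager's operator, and for general operators in all dimensions $n\geq2$.

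\paragraph{\textbf{The operator}}
Let $m\geq1$ be an order function on $\R^{2n}$, see \cite{Zw}. Let $p\in S(m)$ be independent of $h$, let $p_1$ be bounded in $S(m)$, and let
\[
P_h=\Op(p+hp_1),\qquad \Sigma=\overline{p(\R^{2n})},
\]
where $\Op$ is the semiclassical Weyl quantization. We work near a point of $\partial\Sigma$ which is touched by an open disc contained in $\C\setminus\Sigma$. After an affine change of the spectral parameter, the point is $0$ and the disc is $D(i,1)$.

\begin{hypo}\label{H1}
We have $0\in\Sigma$ and $\Sigma\cap D(i,1)=\emptyset$, and $|p|\geq m/C$ outside a compact set. For each $\rho\in\cK:=p^{-1}(0)$ there is $j\geq1$ with $H_{\Rea p}^j\Ima p(\rho)\neq0$.
\end{hypo}

The least such $j$ is the type of $\rho$. It is bounded on the compact set $\cK$, and we denote its maximum by $k\geq2$. Nothing is assumed about the shape of $\cK$.

One example is $-h^2\Delta-i|x|^2-E$ with $E>0$. Another is $-h^2\Delta+V-E$, where $V\in S(1)$, $\Ima V\leq0$, $\limsup_{|x|\to\infty}\Ima V<0$, and $\Ima V$ has zeros, all of them non-degenerate maxima at which $\Rea V<E$. In both cases $k=2$.

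\paragraph{\textbf{Zone of spectral instability}}
The finite type condition comes from the work of N.~Dencker, J.~Sj\"ostrand and M.~Zworski \cite{DSZ}, who proved that it gives $\|P_h^{-1}\|=\mO(h^{-k/(k+1)})$. Sj\"ostrand \cite{Sj10} showed that the resolvent is polynomially bounded in
\[
\Omega_h=\{z\in\C;\ |z|\leq C_0(h\ln h^{-1})^{\frac k{k+1}}\}
\]
for every fixed $C_0$; see also \cite{BM}. We shall see that the eigenvalues of a polynomially small perturbation stop inside this disc.

\paragraph{\textbf{Adding a random perturbation}}
Let $e^1,\dots,e^N$ be an $h$-dependent orthonormal family in $L^2(\R^n)$, and let $\iota:\C^N\to L^2$ be the associated isometry. We study
\begin{equation}\label{pert}
P_h^\delta=P_h+\delta\,\iota X\iota^*,\qquad \iota X\iota^*u=\sum_{a,b\leq N}X_{ab}(u|e^b)e^a .
\end{equation}

\begin{hypo}\label{H2}
The entries $X_{ab}$ are independent, and
\[
\E X_{ab}=\E X_{ab}^2=0,\qquad \E|X_{ab}|^2=1,\qquad\E|X_{ab}|^3\leq C .
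\]
\end{hypo}

\begin{hypo}\label{H3}
We have $N\leq h^{-C}$, and $\|(1-\iota\iota^*)\Op(\chi_0)\|=\mO(h^\infty)$ for some real $\chi_0\in C_0^\infty(\R^{2n})$ equal to $1$ near $\cK$. For some $\kappa>0$,
\[
h^C\leq\delta\sqrt N\leq h^{\frac k{k+1}+\kappa}.
\]
\end{hypo}

\begin{rem}
The entries may be discrete. The family $(e^a)$ only has to cover $\cK$ microlocally; the eigenfunctions of $-h^2\Delta+|x|^2$ below a large fixed energy will do. A Gaussian $X$ has norm of order $\sqrt N$. So the upper bound on $\delta$ says that the perturbation is smaller, by any power of $h$, than the subelliptic scale $h^{k/(k+1)}$ of \cite{DSZ}.
\end{rem}

\section{Main Results}

Let $\|\cdot\|_s$ denote the Schatten norms, and put
\begin{equation}\label{RF}
R(z)=-\delta\,\iota^*(P_h-z)^{-1}\iota,\qquad F(z)=\|R(z)\|_2^2 .
\end{equation}
The Ginibre edge process $\edge$ is the determinantal point process on $\C$ with kernel
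\[
\frac1{2\pi}\,\e^{\zeta\bar\omega-\frac12|\zeta|^2-\frac12|\omega|^2}\operatorname{erfc}\Big(-\frac{\zeta+\bar\omega}{\sqrt2}\Big).
\]
Its intensity tends to $1/\pi$ as $\Rea\zeta\to+\infty$ and has Gaussian decay as $\Rea\zeta\to-\infty$. Point processes are given the vague topology, and eigenvalues are counted with algebraic multiplicity.

\subsection{Dimension $n\geq2$}

\begin{thm}\label{T1}
Let $n\geq2$ and assume Hypotheses \ref{H1}, \ref{H2} and \ref{H3}. If $C_0$ is large enough and $h$ is small, there is exactly one point $z_h=-iy_h\in\Omega_h$ with $y_h\geq0$ and $F(z_h)=1$. Set
\[
\eps_h=\|R(z_h)\|_4^2,\qquad\gamma_h=\frac{\eps_h}{\partial_zF(z_h)} .
\]
Then $y_h\asymp(h\ln h^{-1})^{\frac k{k+1}}$, $|\partial_zF(z_h)|\asymp y_h^{1/k}/h$ and $\eps_h\leq h^{\frac{n-1}{2k+2}-o(1)}$. Moreover,
\[
\sum_{z\in\sigma(P_h^\delta)\cap\Omega_h}\delta_{(z-z_h)/\gamma_h}\longrightarrow\edge
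\]
in distribution as $h\to0$. If the entries are standard complex Gaussians, all correlation measures converge as well.
\end{thm}

The argument of $\gamma_h$ tends to $-\pi/2$, so the half-plane $\Rea\zeta>0$ faces the interior of $\Sigma$. Formula \eqref{trj} below expresses $F(z_h)$ and $\eps_h$ through classical phase space integrals. The next statement shows that, for Gaussian entries, the edge found in Theorem \ref{T1} is the outer edge of the spectrum.

\begin{prop}\label{P0}
In the setting of Theorem \ref{T1}, let the entries be standard complex Gaussians. With probability $1-\mO(h^\infty)$, every eigenvalue $z\in\Omega_h$ of $P_h^\delta$ satisfies
\[
F(z)\geq1-(\ln h)^2\|R(z)\|_4^2 .
\]
\end{prop}

\subsection{Hager's operator}
Let $P_h=hD_x+g(x)$ on $\R/2\pi\mathbb Z$, where $g$ is smooth and $\Ima g$ has exactly two critical points, both non-degenerate. Fix $E\in\R$. In \eqref{pert} we take the normalized Fourier modes of frequency at most $C_1/h$, with $C_1>\sup|E-\Rea g|$.

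For $y$ between the mean $\langle\Ima g\rangle$ and $\max\Ima g$, let $[x_-,x_+]$ be the arc on which $\Ima g\geq y$, and put
\[
\tau(y)=x_+-x_-,\qquad S(y)=\int_{x_-}^{x_+}(\Ima g-y)\,dx .
\]
Fix $y_0$ in this range and $\kappa>1$, and assume $\e^{-S(y_0)/h}\leq\delta\leq h^\kappa$. For small $h$ there is then a solution $y_h>y_0$, with $S(y_h)\geq h$, of
\begin{equation}\label{yh}
\delta\sqrt{\pi/h}\;|\Ima g'(x_+)\Ima g'(x_-)|^{-1/4}\,\e^{S(y)/h}=1 .
\end{equation}

\begin{thm}\label{T2}
Assume Hypothesis \ref{H2}, and let $z_h=E+iy_h$ with $y_h$ as above. Then, in distribution,
\[
\sum_{z\in\sigma(P_h^\delta)}\delta_{i\tau(y_h)(z-z_h)/h}\longrightarrow\sum_{j\in\mathbb Z}\delta_{-\ln\xi+2\pi ij},
\]
where $\xi$ is a standard complex Gaussian variable.
\end{thm}

This covers both situations named in \cite{Vo17}: a pseudospectral boundary close to $\partial\Sigma$, and one inside $\Sigma$, produced by an exponentially small $\delta$. The two theorems describe two kinds of boundary.
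\begin{description}
\item[Crystal, for Hager's operator] The limit has intensity $\varrho(\zeta)=\pi^{-1}\exp(-2\Rea\zeta-\e^{-2\Rea\zeta})$, in agreement with the double exponential decay found in \cite{Vo14}. Its $2$-point measure is singular, namely $\varrho(\zeta)L(d\zeta)\sum_{j\neq0}\delta_{\zeta+2\pi ij}(d\omega)$. The reason is that the resolvent has essentially rank one.
\item[Liquid, for $n\geq2$] The eigenvalues repel quadratically and decorrelate at long range. The reason is that the $n-1$ degrees of freedom transversal to the Hamilton flow produce a growing number of singular values comparable to the largest one.
\end{description}
We do not treat real entries or random potentials.

\subsection{Relation to random matrix theory}
The process $\edge$ was found for the Ginibre ensemble \cite{FH,BS}. It was shown to be universal for matrices with independent entries in \cite{TV,CES}, and for deformations $A+N^{-1/2}X$ in \cite{LZ,CCEJ}. The closest result is that of A.~Campbell, G.~Cipolloni, L.~Erd\H os and H.~C.~Ji \cite{CCEJ}, where the edge is also a level set of a Hilbert--Schmidt norm. It requires $A$ and its resolvent at the edge to be bounded, so that the noise is as large as the operator, and it requires all moments. It therefore does not apply to \eqref{pert}.

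Our proof uses no local law. For Gaussian entries we remove one eigenvalue at a time. This adapts to holomorphic matrix functions the partial Schur decomposition used by A.~Maltsev and M.~Osman \cite{MO}, and like them we use a duality formula for characteristic polynomials, cf.~\cite{Gr}. For general entries we combine the sampling argument of T.~Tao and V.~Vu \cite{TV} with the interpolation of A.~Knowles and J.~Yin \cite{KY}. The comparison closes because the entrywise $\ell^3$ norm of the resolvent controls its own variation. Representing the resolvent through the semigroup is the idea of \cite{Sj10}; we need traces in addition to upper bounds. The rank one mechanism behind Theorem \ref{T2} is already present in \cite{DH,Ha}.

\paragraph{\textbf{Organisation of this paper}}
Section \ref{S3} reduces the problem to the zeros of a determinant, states a general result on such zeros (Proposition \ref{PA}), and gives a formula for their intensity. Section \ref{S4} verifies the hypotheses of that result for $P_h$. Section \ref{S5} proves it for Gaussian entries, and Section \ref{S6} in general. Section \ref{S7} contains the proofs of the main results.

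\paragraph{\textbf{Notation}}
We put $\Lambda=\ln h^{-1}$. We write $u\prec v$ if $|u|\leq C_\eta h^{-\eta}v$ for every $\eta>0$. Lebesgue measure is denoted by $L$, and $\wedge^jB$ is the $j$th exterior power of $B$. The letter $G$ always denotes an $N\times N$ matrix of independent standard complex Gaussians.

\section{A formula for the intensity measure}\label{S3}

\subsection{Reduction to a determinant}
By the Weinstein--Aronszajn formula, the eigenvalues of $P_h^\delta$ in the resolvent set of $P_h$ are, with multiplicities, the zeros of
\[
f(z)=f_R(z)=\det(1-XR(z)).
\]
We study $f$ for a general holomorphic matrix function $R$. If $f\equiv0$, an event whose probability will turn out to be $o(1)$, we define the process of zeros to be empty.

\begin{defn}\label{adm}
An $h$-dependent holomorphic function $R:D(0,r)\to\C^{N\times N}$, with $N\leq h^{-C}$, is admissible with parameter $\eps=\eps(h)>0$ if, for some fixed $c_0>0$,
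\begin{enumerate}
\item[(A1)] $r^{-1}\prec1$ and $\sup_z\|R(z)\|_2\prec1$;
\item[(A2)] $\|R(0)\|_2^2=1+o(\eps)$, $\ \tr R'(0)R(0)^*=1+o(1)$, $\ \|R(0)\|_4^2=(1+o(1))\eps$;
\item[(A3)] $\|R(0)\|^2\prec h^{c_0}\eps$.
\end{enumerate}
\end{defn}

\begin{prop}\label{PA}
Let $R$ be admissible and let $X$ satisfy Hypothesis \ref{H2}. Then the zeros of $\zeta\mapsto f(\eps\zeta)$ converge in distribution to $\edge$. For $X=G$ all correlation measures converge.
\end{prop}

From $N^{-1}\|R\|_2^4\leq\|R\|_4^4\leq\|R\|^2\|R\|_2^2$ we get $N^{-1/2}/2\leq\eps\prec h^{c_0}$. By the Cauchy estimates, $\|R(\eps\zeta)-R(0)\|_2\prec\eps$. Hence, uniformly for $\zeta,\omega$ in compact sets,
\begin{equation}\label{micro}
\begin{gathered}
\|R(\eps\zeta)\|^2\prec h^{c_0}\eps,\qquad\|R(\eps\zeta)-R(0)\|_4=o(\eps^{1/2}),\\
\tr R(\eps\zeta)R(\eps\omega)^*=1+\eps(\zeta+\bar\omega)+o(\eps).
\end{gathered}
\end{equation}
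The minors of $X$ are orthogonal in $L^2$, and those of size $j$ have squared norm $j!$. So for any matrices $B,B'$, and for every law allowed by Hypothesis \ref{H2},
\begin{equation}\label{L2}
\begin{gathered}
\E|\det(1-XB)|^2=\sum_jj!\,\|{\wedge^j}B\|_2^2\leq\sum_{j\leq N}\|B\|_2^{2j},\\
\E|\det(1-XB)-\det(1-XB')|^2=\sum_jj!\,\|{\wedge^j}B-{\wedge^j}B'\|_2^2 .
\end{gathered}
\end{equation}
Such second moment identities were used in \cite{BCG}.

\subsection{Counting zeros}
In the rest of this section $X=G$, and $R$ is any holomorphic matrix function. For $x\in\C^N$ define a measure on an ellipsoid by
\[
\mu_{z,x}(du)=\delta_0\big(|R(z)(u+x)|^2-1\big)\,\pi^{-N}\e^{-|u|^2}L(du),\qquad\mu_z=\mu_{z,0}.
\]
Its total mass is the density at $1$ of $|R(z)(u+x)|^2$, for $u$ a standard Gaussian vector.

\begin{lem}\label{KR}
Almost surely all zeros of $f$ are simple. For measurable $\Phi\geq0$, with $v=R(z)u$,
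\[
\E\sum_{f(z)=0}\Phi(z,G)=\frac1\pi\iint\E\big[|f'(z)|^2\Phi(z,G)\,\big|\,Gv=u\big]\,\mu_z(du)\,L(dz).
\]
\end{lem}

\begin{proof}
The triples $(z,[u],G)$ with $[u]\in\mathbb P^{N-1}$ and $u-GR(z)u=0$ form a complex manifold of dimension $N^2$, since $R(z)u\neq0$ on this set. Take $|u|=1$ as the first vector of an orthonormal basis. The first column of $1-GR(z)$ then vanishes, so the Jacobian of the equation with respect to $(z,[u])$ has modulus $|f'(z)|$.

Sard's theorem for the projection onto $G$ now gives simplicity. The area formula (the Kac--Rice formula) gives the stated identity with $\pi^{-1}\mu_z(du)$ replaced by
\[
(\pi|Ru|^2)^{-N}\e^{-1/|Ru|^2}\,d[u],\qquad|u|=1,
\]
where $d[u]$ is the Fubini--Study volume. This is the image of $\pi^{-1}\mu_z$ in $\mathbb P^{N-1}$, because $L(du)=\pi s^{N-1}ds\,d[u]$ with $s=|u|^2$.
\end{proof}

Let $v$ be a unit vector. When $G(1-vv^*)$ is fixed, $f(z)$ and $f'(z)$ are affine functions of the standard Gaussian vector $Gv$. Therefore
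\begin{equation}\label{aff}
\E\big[|f'(z)|^2\,\big|\,Gv=u\big]\leq(1+|u|^2)\,\E|f'(z)|^2 .
\end{equation}
Given $Gv=u$, we may write $G=uv^*+G'(1-vv^*)$ with $G'$ distributed like $G$. Factoring out $1-uv^*R$ gives
\begin{equation}\label{cond}
\det(1-GR)=(1-v^*Ru)\det(1-G'\widetilde R),\qquad\widetilde R=(1-vv^*)\Big(R+\frac{Ru\,v^*R}{1-v^*Ru}\Big).
\end{equation}
Suppose now that $v=R(z_1)u$, and set
\[
w(z)=\frac{R(z)-R(z_1)}{z-z_1}\,u,\qquad\vartheta(z)=v^*w(z).
\]
Then $1-v^*R(z)u=(z_1-z)\vartheta(z)$ and $(1-vv^*)R(z)u=(z-z_1)(1-vv^*)w(z)$. So, where $\vartheta\neq0$, formula \eqref{cond} becomes
\begin{equation}\label{defl}
f_R(z)=(z_1-z)\,\vartheta(z)\,f_{\widetilde R}(z),\qquad\widetilde R(z)=R(z)-\frac{w(z)\,v^*R(z)}{\vartheta(z)},
\end{equation}
with $f_{\widetilde R}$ formed from $G'$. Thus removing a zero leads to a determinant of the same kind.

\section{Stationary Phase}\label{S4}

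We assume Hypotheses \ref{H1} and \ref{H3}, and $R$, $F$ are as in \eqref{RF}. Put
\[
D=C_0(h\Lambda)^{\frac k{k+1}},\qquad T=M(h\Lambda)^{\frac1{k+1}},\qquad\lambda=(h/T)^{1/2},
\]
with a large constant $M$ to be chosen. Since $k\geq2$, we have $\lambda\leq T$. The aim of this section is the following.

\begin{prop}\label{PR}
If $C_0$ is large and $h$ is small, the resolvent of $P_h$ is polynomially bounded in $\{|z|\leq3D/2\}$, and $F(-iy)=1$ has exactly one solution $y_h\in[0,D]$. It satisfies $y_h\asymp D$. With $z_h=-iy_h$,
\begin{enumerate}
\item $\|R(z)\|_2=\mO(1)$ for $|z-z_h|\leq h/(2T)$;
\item $\partial_zF(z_h)=ih^{-1}(\bar t+o(T))$ with $\bar t\asymp T$ positive;
\item $\|R(z_h)\|^2\prec T^{(n-1)/2}\|R(z_h)\|_4^2$.
\end{enumerate}
\end{prop}

We use the standard calculus of \cite{Zw}, also for symbols which lose a factor $\lambda^{-1}$ per derivative. For these, composition and Egorov's theorem have full expansions by differential operators, and each term gains a factor $h/\lambda^2=T$. Since the terms are local, pointwise bounds on a symbol and its derivatives by a common weight pass to each term.

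\subsection{Reduction to a bounded operator}
By Hypothesis \ref{H1}, $|1+ip|\geq m/C$ and $\Ima p\leq|p|^2/2$. So $\widetilde P=P_h(1+iP_h)^{-1}$ has a symbol in $S(1)$, with principal part $p/(1+ip)=a-iq$, where
\[
a=\frac{\Rea p}{|1+ip|^2},\qquad q=\frac{|p|^2-\Ima p}{|1+ip|^2}\geq\frac{|p|^2}{2|1+ip|^2}.
\]
Thus $q\geq0$ vanishes exactly on $\cK$, and is bounded below outside each neighbourhood of $\cK$. With $\tilde z=z/(1+iz)$,
\begin{equation}\label{moeb}
(P_h-z)^{-1}=(1+iz)^{-2}(\widetilde P-\tilde z)^{-1}-i(1+iz)^{-1}.
\end{equation}

Let $\phi_t=\exp tH_a$. On $\{a=0\}$ this flow is a time change of that of $\Rea p$, and near $\cK$ the function $q$ is there a non-vanishing multiple of $\Ima p$. Hence $da\neq0$ on $\cK$, we have $\sum_{j\leq k}|H_a^jq|\geq1/C$ everywhere, and $q(\phi_t\rho_0)=\mO(t^k)$ for some $\rho_0\in\cK$. Set
\[
\psi_t(\rho)=\frac1h\int_0^tq(\phi_s\rho)\,ds .
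\]
Expand $q(\phi_s\rho)$ to order $k$ in $s$, and use the equivalence of norms on polynomials of degree at most $k$. This gives, for $0\leq t\leq T$,
\begin{equation}\label{psilow}
\psi_t\geq2c\,t^{k+1}/h,
\end{equation}
with $c>0$ depending only on $p$.

For $|\tilde z|\leq2D$, the function $|\e^{it\tilde z/h}|\e^{-ct^{k+1}/h}$ is bounded on $t\geq0$ by $h^{-A_0}$, with $A_0$ independent of $M$. We choose $M$ so large that this function is at most $h^{A_0+2}$ for $t\geq T/2$. Then we choose $\sigma\in\,]0,1/2[$ so small that $\e^{2\sigma TD/h}\leq h^{-\kappa/4}$. The same Taylor expansion, together with $T^{k+1}\leq\lambda^2$, gives
\begin{equation}\label{qsup}
\sup_{|s|\leq CT}q(\phi_s\rho)\leq C'\lambda^2(1+\psi_t(\rho)),\qquad\sigma T/4\leq t\leq T .
\end{equation}

\subsection{The semigroup}

\begin{lem}\label{semi}
For each $A>0$ there is a symbol $w_t=\e^{-\psi_t}(1+c_t)$ such that
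\[
\e^{-it\widetilde P/h}=\e^{-it\Op(a)/h}\Op(w_t)+\mO(h^A),\qquad0\leq t\leq T,
\]
and, for all $\alpha$,
\[
|(\lambda\partial_\rho)^\alpha\psi_t|\leq C_\alpha(1+\psi_t),\qquad|(\lambda\partial_\rho)^\alpha c_t|\leq C_\alpha T(1+\psi_t)^{C_\alpha}.
\]
For $t\geq\sigma T/4$ these bounds also hold with $\partial_{t,\rho}$ in place of $\partial_\rho$.
\end{lem}

\begin{proof}
By Egorov's theorem, $W(t)=\e^{it\Op(a)/h}\e^{-it\widetilde P/h}$ solves $hW'=-\Op(b_t)W$ with $b_t-q\circ\phi_t\in hS(1)$. By the sharp G\aa rding inequality, the propagator of this equation is bounded. Since $q\geq0$, we have $|\nabla q|\leq C\sqrt q$, and Cauchy--Schwarz gives
\begin{equation}\label{gla}
|\nabla\psi_t|\leq C\lambda^{-1}\psi_t^{1/2},\qquad\int_0^t\lambda^{-1}|\nabla b_s|\,ds\leq CT(1+\psi_t)^{1/2}.
\end{equation}
Derivatives of $\psi_t$ of order at least two are $\mO(T/h)=\mO(\lambda^{-2})$. This proves the first bound.

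Insert $W=\Op(\e^{-\psi}u)$ and truncate the composition formula at a high order. The equation becomes $\partial_tu=-\mathcal Lu$, where $\mathcal L$ is a differential operator in $\lambda\partial_\rho$. Each coefficient of $\mathcal L$ is a sum of polynomials in the $(\lambda\partial)^\alpha\psi$, each multiplied by one of
\[
h^{-1}(b_t-q\circ\phi_t),\qquad\lambda^{-1}\partial b_t,\qquad h^{j-1}\lambda^{-j}\partial^jb_t\quad(j\geq2).
\]
By \eqref{gla}, and since $\psi_s\leq\psi_t$ for $s\leq t$, the absolute values of the coefficients and of their $\lambda\partial_\rho$ derivatives have integrals over $[0,t]$ which are $\mO(T(1+\psi_t)^C)$. So the iterates $u_0=1$, $u_{j+1}=-\int_0^t\mathcal Lu_j\,ds$ satisfy
\[
|(\lambda\partial_\rho)^\alpha u_j|\leq CT^j(1+\psi_t)^C .
\]
Take $c_t=u_1+\dots+u_J$ with $J$ large. The Calder\'on--Vaillancourt theorem and Duhamel's formula give the error $\mO(h^A)$.

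For $t\geq\sigma T/4$, \eqref{qsup} and $|\nabla q|\leq C\sqrt q$ give $|(\lambda\partial_{t,\rho})^\alpha(q\circ\phi_t)|\leq C\lambda^2(1+\psi_t)$. The bounds with time derivatives now follow by differentiating the equations $\partial_t\psi=h^{-1}q\circ\phi_t$ and $\partial_tu_{j+1}=-\mathcal Lu_j$, because $\lambda\leq T$.
\end{proof}

Fix $A$ so large that $h^A\e^{2TD/h}\leq h^{A_0+2}$. By \eqref{psilow}, $\|\e^{-it\widetilde P/h}\|\leq C\e^{-ct^{k+1}/h}+\mO(h^A)$. The identity
\[
(\widetilde P-\tilde z)\,\frac ih\int_0^T\e^{-it(\widetilde P-\tilde z)/h}dt=1-\e^{-iT(\widetilde P-\tilde z)/h}
\]
then shows that, for $|\tilde z|\leq2D$, the resolvent $(\widetilde P-\tilde z)^{-1}$ exists, is polynomially bounded, and equals $\frac ih\int_0^{T/2}\e^{-it(\widetilde P-\tilde z)/h}dt+\mO(h)$.

Choose $\theta\in C_0^\infty(\R;[0,1])$ with support $[\sigma/4,1]$, equal to $1$ on $[\sigma/2,3/4]$, and with $|\theta^{(j)}|\leq C_j\theta(1+|\ln\theta|)^{2j}$. A function behaving like $\e^{-1/s}$ at the two ends will do. Choose $\chi\in C_0^\infty$ equal to $1$ near $\cK$ and supported very close to $\cK$. Put
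\[
\cR(\tilde z)=\frac ih\int\theta(t/T)\,\e^{it\tilde z/h}\,\e^{-it\Op(a)/h}\Op(\chi w_t)\,dt .
\]
The cutoff $\chi$ changes this by $\mO(h^\infty)$ only. The times $t\leq\sigma T$ contribute $\mO(Th^{-1-\kappa/4})$ to the resolvent. So \eqref{moeb} and Hypothesis \ref{H3} give
\begin{equation}\label{RR}
R(z)=-\delta(1+iz)^{-2}\iota^*\cR(\tilde z)\iota+\mathcal E(z),\qquad\|\mathcal E(z)\|\leq h^{\kappa/2}N^{-1/2}.
\end{equation}
Since $\cR$ is microlocalized where $\chi_0=1$, we also have $\iota\iota^*\cR\,\iota\iota^*=\cR+\mO(h^\infty)$ in trace norm.

\subsection{Traces}
Let $L_0$ be the Liouville measure on $\{a=0\}$, restricted to a small neighbourhood of $\cK$.

\begin{lem}\label{trace}
Let $b(s,\rho)$ be supported in $|s|\leq CT$ and close to $\cK$. Suppose that, for all $\alpha$, we have $(\lambda\partial_{s,\rho})^\alpha b\prec\mathsf m$ modulo $\mO(h^\infty)$, where $0\leq\mathsf m(s,\rho)\leq h^{-C}$. Then
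\[
\int\tr\big(\e^{-is\Op(a)/h}\Op(b(s))\big)ds=(2\pi h)^{1-n}\int\big(b(0,\rho)+o(1)\,\mathsf m(0,\rho)\big)L_0(d\rho)+\mO(h^\infty).
\]
\end{lem}

\begin{proof}
By a partition of unity and the normal form for operators of real principal type \cite[Chapter 12]{Zw}, we may assume that $\Op(a)=hD_{x_1}$. The flow stays in the chart because $T\to0$. The left hand side is then
\[
(2\pi h)^{-n}\iint\e^{-is\xi_1/h}\,b(s,x,\xi)\,ds\,dx\,d\xi .
\]
Stationary phase in $(s,\xi_1)$ gives a full expansion with terms $\mathrm{const}\cdot h^j\partial_s^j\partial_{\xi_1}^jb|_{s=\xi_1=0}$. The $j$th term is $\prec T^j\mathsf m$ modulo $\mO(h^\infty)$.
\end{proof}

Let $z=-iy$ with $0\leq y\leq D$, so that $\tilde z=-id$ with $d=y/(1+y)$. Put
\[
\Gamma(t,\rho)=\theta(t/T)\,\e^{td/h-\psi_t(\rho)},\qquad\Gamma_*=\max_{t,\ a(\rho)=0}\Gamma(t,\rho).
\]
By Lemma \ref{semi}, the amplitude $\theta(t/T)\e^{td/h}\chi w_t$ equals $(1+o(1))\Gamma$, and its $\lambda\partial_{t,\rho}$ derivatives are $\prec\Gamma$, both modulo $\mO(h^\infty)$.

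Write $(\cR\cR^*)^j$, at $\tilde z=-id$, as an integral over times $t_1,s_1,\dots,t_j,s_j$. Move all the unitary groups to the left by Egorov's theorem. The integrand becomes $\e^{-is\Op(a)/h}\Op(b)$ with $s=\sum(t_i-s_i)$, and the $i$th pair of amplitudes is transported by $\phi_{r_i}$, where $r_i=-s_i+\sum_{i'>i}(t_{i'}-s_{i'})$. Use $s$ as a variable in place of $t_1$. Lemma \ref{trace} gives
\begin{equation}\label{trj}
\|\cR\|_{2j}^{2j}=\frac{1+o(1)}{h^{2j}(2\pi h)^{n-1}}\iint\prod_{i=1}^j\Gamma(t_i,\phi_{r_i}\rho)\,\Gamma(s_i,\phi_{r_i}\rho)\,L_0(d\rho)\,d\mathbf t+\mO(h^\infty),
\end{equation}
where $d\mathbf t$ is integration over the times other than $t_1$, and $t_1$ is fixed by $s=0$.

If $|\tilde z+id|\leq h/T$, the factor $\e^{it(\tilde z+id)/h}$ can be included in the amplitude. The same argument then gives, uniformly for $\tilde z,\tilde w$ in this disc,
\begin{equation}\label{trK}
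\tr\cR(\tilde z)\cR(\tilde w)^*=\|\cR(-id)\|_2^2\Big(\int\e^{it(\tilde z-\overline{\tilde w}+2id)/h}\nu(dt)+o(1)\Big)+\mO(h^\infty).
\end{equation}
Here $\nu$ is the probability measure on $[\sigma T/4,T]$ with density proportional to $\int\Gamma(t,\rho)^2L_0(d\rho)$.

\begin{lem}\label{mult}
At $\tilde z=-id$ we have $\|\cR\|\prec(1+\Gamma_*)T/h$. If $\Gamma_*\geq h^{-\kappa/2}$, then
\[
T^{1-n}(\Gamma_*T/h)^4\prec\|\cR\|_4^4 .
\]
\end{lem}

\begin{proof}
By \eqref{trj}, $\|\cR\|^{2j}\leq C_jh^{1-n}T^{-1}(\Gamma_*T/h)^{2j}+\mO(h^\infty)$ for every $j$. This proves the first bound.

Now let $\Gamma_*\geq h^{-\kappa/2}$, and let the maximum be attained at $(t_*,\rho_*)$. Our choice of $M$ and $\sigma$ forces $\sigma T\leq t_*\leq T/2$, so $\theta=1$ near $t_*/T$. Also $\psi_{t_*}(\rho_*)\leq C\Lambda$, so $\rho_*$ is close to $\cK$. By \eqref{qsup},
\[
|\partial_t\psi_t|+|H_a\psi_t|\leq C(1+\psi_t)/T .
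\]
Together with \eqref{gla} and $d/h\leq C\Lambda/T$, this shows that $\Gamma(t,\phi_r\rho)\geq\Gamma_*/C$ whenever $|t-t_*|+|r|\leq CT\Lambda^{-2}$ and $|\rho-\rho_*|\leq\lambda/\Lambda$.

The flow box
\[
\mathcal B=\{\phi_r\rho;\ a(\rho)=0,\ |\rho-\rho_*|\leq\lambda/\Lambda,\ |r|\leq T\Lambda^{-2}\}
\]
has Liouville measure at least $T\lambda^{2n-2}\Lambda^{-C}$. In \eqref{trj} with $j=2$, keep only the times within $T\Lambda^{-2}$ of $t_*$ and the points with $\phi_{-t_*}\rho\in\mathcal B$. The integrand is non-negative, so
\[
\|\cR\|_4^4\geq\Lambda^{-C}h^{-4}h^{1-n}\,T^3\,T\lambda^{2n-2}\,\Gamma_*^4 .
\]
Since $\lambda^2/h=1/T$, this is the second bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PR}]
Suppose that $F(-iy)\geq1$. Then $\|R\|\geq N^{-1/2}$ and $\|R\|_4\geq N^{-1/4}$. So by \eqref{RR}, each of the norms $\|R\|$, $\|R\|_2$, $\|R\|_4$ equals $(1+o(1))\delta$ times the same norm of $\cR$. By Lemma \ref{mult} and Hypothesis \ref{H3}, we get $1\prec\delta\sqrt N(1+\Gamma_*)T/h\prec h^\kappa(1+\Gamma_*)$. Hence $\Gamma_*\geq h^{-\kappa/2}$, and the two bounds of Lemma \ref{mult} give (3). Since $\Gamma_*\leq\exp(Cd^{1+1/k}/h)$ by \eqref{psilow}, we also get $y\geq D/C$. In particular $F(0)<1$.

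Next let $y=D$. We have $\psi_t(\rho_0)\leq Ct^{k+1}/h$. Taking for $t$ a small multiple of $d^{1/k}$ gives
\[
\e^{td/h-\psi_t(\rho_0)}\geq\exp(c'C_0^{1+1/k}\Lambda),
\]
with $c'>0$ depending only on $p$. For large $C_0$, our choice of $M$ and $\sigma$ places this $t$ in $[\sigma T,T/2]$, so the same lower bound holds for $\Gamma_*$. As $\delta\geq h^C$, Lemma \ref{mult} and \eqref{RR} give $F(-iD)>1$ if $C_0$ is large. So a solution $y_h$ exists.

At any solution, \eqref{RR} and \eqref{trK} give (1), and they give
\[
\tr R(z)R(z_h)^*=\int\e^{it(z-z_h)/h}\nu(dt)+o(1),\qquad|z-z_h|\leq h/(2T).
\]
Both the trace and the integral are holomorphic in $z$. Cauchy's formula yields (2) with $\bar t=\int t\,d\nu$. Thus $\frac d{dy}F(-iy)=2\Rea(-i\partial_zF)>0$ at every solution, and the solution is unique.
\end{proof}

\section{Gaussian entries}\label{S5}

In this section $R$ is admissible and $X=G$. All statements are uniform for the rescaled variables $\zeta,\eta$ in compact sets. Let $\mathfrak n(x)=(2\pi)^{-1/2}\e^{-x^2/2}$.

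\subsection{The measures $\mu_{z,x}$}

\begin{lem}\label{ell}
Let $z=\eps\zeta$. Then $\eps\mu_z(\C^N)\to\mathfrak n(2\Rea\zeta)$. Uniformly in $x\in\C^N$ and in the non-zero matrix $B$,
\begin{equation}\label{expo}
\int\exp\frac{|u^*Bu-\tr B|}{4\|B\|_2}\,d\mu_{z,x}\leq\frac C\eps,\qquad\int\exp\frac{|Bu|^2}{4\|B\|_2^2}\,d\mu_{z,x}\leq\frac C\eps .
\end{equation}
\end{lem}

\begin{proof}
Let $s_j$ be the singular values of $R(z)$, and let $u$ be a standard Gaussian vector. The characteristic function of $\eps^{-1}|R(z)(u+x)|^2$ is bounded in modulus by $\prod_j(1+t^2s_j^4/\eps^2)^{-1/2}$. By \eqref{micro}, the numbers $s_j^4/\eps^2$ are $o(1)$ and have sum $1+o(1)$. Splitting them into two groups of comparable sums, we bound the product by $(1+ct^2)^{-1}$. Hence the density of $|R(z)(u+x)|^2$ is at most $C/\eps$.

For $x=0$, the variable $\eps^{-1}(|R(z)u|^2-1)$ has mean $2\Rea\zeta+o(1)$ and variance $1+o(1)$, and it is asymptotically normal by Lyapunov's theorem. The bound on the characteristic function gives convergence of the densities. This is the first claim.

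Let $H$ be Hermitian with $\|H\|_2\leq1/2$. Multiplying the standard Gaussian density by $\e^{u^*Hu-\tr H}$ gives the Gaussian density of covariance $(1-H)^{-1}$, times the bounded constant $\e^{-\tr H}/\det(1-H)$. The singular values of $R(z)(1-H)^{-1/2}$ are comparable to the $s_j$, so the density bound applies again. Thus $\int\e^{u^*Hu-\tr H}d\mu_{z,x}\leq C/\eps$. Taking for $\pm H$ the real and imaginary parts of $B/(2\|B\|_2)$ gives the first inequality in \eqref{expo}. Applying it to $B^*B$ gives the second.
\end{proof}

\subsection{Moments of the determinant}

\begin{lem}\label{mom}
For each $l\geq1$,
\[
\eps^{l^2}\E\prod_{i=1}^l|f(\eps\eta_i)|^2\to D_l(\eta):=\pi^{-l^2}\int_{\C^{l\times l}}\e^{\sum_{i,j}|Y_{ij}|^2(\eta_i+\bar\eta_j)-\frac12\tr(YY^*)^2}L(dY).
\]
Moreover, for $R=R(\eps\zeta)$,
\begin{equation}\label{sums}
\sum_jj!\,\|{\wedge^j}R\|_2^2\leq C\eps^{-1},\qquad\sum_j(j+1)!\,\|{\wedge^j}R\|_2^2\leq C\eps^{-2}.
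\end{equation}
\end{lem}

\begin{proof}
Let $R_i=R(\eps\eta_i)$, and let $\mathbf R=\bigoplus R_i$ act on $\C^l\otimes\C^N$. Let $Q$ be an $l\times l$ standard Gaussian matrix and $\mathbf Q=Q\otimes1$. We start from the duality formula
\begin{equation}\label{dual}
\E\prod_i|f(\eps\eta_i)|^2=\E\det(1+\mathbf R\mathbf Q\mathbf R^*\mathbf Q^*).
\end{equation}
To verify it, let $A_j$ be $\mathbf R^{\otimes j}$ composed with the antisymmetrizing projection, and let $B_j$ be its partial trace over $(\C^l)^{\otimes j}$. Then $\prod_if(\eps\eta_i)=\sum_j(-1)^j\tr(G^{\otimes j}B_j)$, and $B_j$ commutes with permutations of the factors. By Wick's formula the left hand side of \eqref{dual} is $\sum_jj!\|B_j\|_2^2$. The right hand side is $\sum_j\E\tr(A_j\mathbf Q^{\otimes j}A_j^*\mathbf Q^{*\otimes j})$. On antisymmetric tensors, permuting the factors $\C^l$ is, up to sign, the same as permuting the factors $\C^N$ inversely. So each of the $j!$ Wick pairings in this sum contributes $\|B_j\|_2^2$.

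Put $Q=\eps^{-1/2}Y$ and $Z=\mathbf R\mathbf Q\mathbf R^*\mathbf Q^*$. For fixed $Y$, \eqref{micro} gives $\|Z\|\to0$, $\|Z\|_2=\mO(1)$, and
\[
\tr Z-\|Q\|_2^2\to\sum|Y_{ij}|^2(\eta_i+\bar\eta_j),\qquad\tr Z^2\to\tr(YY^*)^2 .
\]
Thus $\e^{-\|Q\|_2^2}\det(1+Z)$ tends to the integrand of $D_l$.

It remains to dominate it. By Cauchy--Schwarz on exterior powers, $|\det(1+Z)|^2$ is at most the product of the determinants $\det(1+V^*V)$ for $V=\mathbf R\mathbf Q$ and $V=\mathbf R^*\mathbf Q^*$. In both cases $\|V\|_2^2\leq\|Q\|_2^2+C\|Y\|_2^2$. Also, $V$ has a block equal to some $R_i$ or $R_i^*$ times a scalar of modulus at least $\|Q\|_2/l$, so its singular values satisfy $s_j(V)\geq\|Q\|_2s_j(R_i)/l$. The function $x-\ln(1+x)$ is increasing and is at least $x^2/(2+2x)$. Hence
\[
\ln\det(1+V^*V)-\|Q\|_2^2\leq C\|Y\|_2^2-\frac{c\|Y\|_2^4}{1+o(1)\|Y\|_2^2}\leq C'-\|Y\|_2^2 .
\]
Dominated convergence gives the limit. For $l=1$, the two sums in \eqref{sums} are the expectations of $\det(1+|Q|^2RR^*)$ and of $|Q|^2\det(1+|Q|^2RR^*)$, and the same bound estimates them.
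\end{proof}

Let $\mathcal N$ be the number of zeros of $f(\eps\,\cdot)$ in a fixed disc. We need the rough bound
\begin{equation}\label{rough}
\E\,\mathcal N^l\leq h^{-C_l}\qquad\text{for every }l .
\end{equation}
By Jensen's formula, $\mathcal N\leq C(\ln\sup|f(\eps\,\cdot)|-\ln|f(0)|)$, with the supremum taken over a larger disc. The first term is controlled by Lemma \ref{mom} and the mean value inequality. For the second we use the Carbery--Wright inequality \cite{CW}: a real polynomial $U\not\equiv0$ of degree at most $d$ in independent Gaussians satisfies $\PP(|U|\leq t\,\E|U|)\leq Cd\,t^{1/d}$. Apply it to $U=|f(0)|^2$, for which $d=2N$ and $\E U\geq1$. This proves \eqref{rough}.

\subsection{Correlation functions}
Put $D_0=1$. For $\zeta\in\C^j$ and $\eta\in\C^l$, define
\[
\varrho_{j,l}(\zeta;\eta)=\pi^{-j}D_{j+l}(\zeta,\eta)\prod_a\mathfrak n(2\Rea\zeta_a)\prod_{a<b}|\zeta_a-\zeta_b|^2\prod_{a,i}|\zeta_a-\eta_i|^2 .
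\]

\begin{prop}\label{PG}
For all $j,l\geq0$ and all continuous $\varphi$ with compact support in $\C^j$,
\begin{equation}\label{ind}
\eps^{l^2}\,\E\Big[\sum\varphi(\zeta_1,\dots,\zeta_j)\prod_{i=1}^l|f(\eps\eta_i)|^2\Big]\to\int\varphi(\zeta)\varrho_{j,l}(\zeta;\eta)L(d\zeta),
\end{equation}
where the sum runs over $j$-tuples of distinct zeros of $f(\eps\,\cdot)$.
\end{prop}

\begin{proof}
We use induction on $j$, for all $l$ and all admissible $R$ at once. The case $j=0$ is Lemma \ref{mom}. We include in the statement its uniformity for $\eta$ in compact sets, and for $\varphi$ in equicontinuous bounded families with a common compact support. Since it holds along every sequence of admissible functions, it is automatically uniform over any collection of functions $R$ satisfying (A1)--(A3) uniformly.

\emph{Good vectors.} Let $z_1=\eps\zeta_1$ and $B_1=R(z_1)^*R'(z_1)$. Let $B_2^*B_2$ be the mean of $R^*R$ over the circle $|z|=r/2$. We may assume $r\leq1$. We have $\tr B_1=1+o(1)$, $\|B_1\|_2\prec\eps^{1/2}$ and $\|B_2\|_2\prec1$. Call a vector $u$ with $|R(z_1)u|=1$ good if
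\[
|u^*B_1u-\tr B_1|\leq\Lambda^2\|B_1\|_2\quad\text{and}\quad|B_2u|\leq\Lambda\|B_2\|_2 .
\]
By \eqref{expo}, the integral of $1+|u|^2$ over the other vectors, with respect to $\mu_{z_1}$, is $\mO(h^\infty)$.

Call a zero $z_1$ good if the corresponding null vector $u$ of $1-GR(z_1)$ is good. By Lemma \ref{mom} and Cauchy's formula, $\E|f'(z_1)|^2\leq h^{-C}$. So Lemma \ref{KR} and \eqref{aff} show that, with probability $1-\mO(h^\infty)$, all zeros with $\zeta_1$ in a given compact set are good. By H\"older's inequality, \eqref{rough} and Lemma \ref{mom}, we may restrict the sum in \eqref{ind} to good $\zeta_1$, with error $\mO(h^\infty)$.

\emph{Removing a good zero preserves admissibility.} Let $u$ be good, and use the notation of \eqref{defl}. Cauchy's formula gives $|w(z)|\leq Cr^{-1}|B_2u|\prec1$ for $|z|\leq r/4$. Also $\vartheta(z_1)=u^*B_1u=1+o(1)$. So $|\vartheta|\geq1/2$ on a disc $D(0,r')$ with $1/r'\prec1$, and $\vartheta(\eps\zeta)=1+o(1)$.

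On this disc, $\Delta=\widetilde R-R$ has rank at most one and $\|\Delta(z)\|_2\prec\|R(z)\|$. This gives (A1) and (A3) for $\widetilde R$. At $z=0$ we have $\|\Delta\|_1\prec\|R\|$. Since $\Delta'$ has rank at most two, we also have $\|\Delta'\|_1\prec1$. Hence, at $z=0$,
\[
\|\widetilde R\|_2^2-\|R\|_2^2\prec\|R\|^2,\qquad\|\widetilde R\|_4-\|R\|_4\prec\|R\|,\qquad\tr\widetilde R'\widetilde R^*-\tr R'R^*\prec\|R\| .
\]
By (A3) these are $o(\eps)$, $o(\eps^{1/2})$ and $o(1)$ respectively. So $\widetilde R$ is admissible with the same $\eps$, uniformly in $\zeta_1$ and in good $u$.

\emph{The induction step.} Apply Lemma \ref{KR} to the sum over $\zeta_1$. By \eqref{defl}, the other zeros are those of $f_{\widetilde R}$, and
\[
|f'(z_1)|^2\prod_i|f(\eps\eta_i)|^2=(1+o(1))\,\eps^{2l}\prod_i|\zeta_1-\eta_i|^2\;|f_{\widetilde R}(z_1)|^2\prod_i|f_{\widetilde R}(\eps\eta_i)|^2 .
\]
By the induction hypothesis for $\widetilde R$, with $l+1$ in place of $l$, the conditional expectation in Lemma \ref{KR} equals
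\[
\eps^{2l-(l+1)^2}\Big(\prod_i|\zeta_1-\eta_i|^2\int\varphi(\zeta_1,\zeta')\,\varrho_{j-1,l+1}(\zeta';\eta,\zeta_1)L(d\zeta')+o(1)\Big).
\]
The good vectors have $\mu_{z_1}$-measure $\eps^{-1}(\mathfrak n(2\Rea\zeta_1)+o(1))$, and $L(dz_1)=\eps^2L(d\zeta_1)$. The powers of $\eps$ combine to $\eps^{-l^2}$, and we obtain \eqref{ind}.
\end{proof}

The limits $\varrho_{j,0}$ do not depend on $R$, so one example identifies them. Take $R(z)=N^{-1/2}\e^z\,\mathrm{Id}$ and $h=1/N$, which is admissible with $\eps=N^{-1/2}$. The zeros of $f(\eps\,\cdot)$ are the numbers $-\sqrt N\ln\mu$, where $\mu$ runs over the eigenvalues of $N^{-1/2}G$. By \cite{FH,BS}, their correlation functions converge locally uniformly to those of $\edge$. Hence $\varrho_{j,0}$ is the $j$-point function of $\edge$. It is bounded by $\pi^{-j}$, so the method of moments applies. This proves Proposition \ref{PA} for $X=G$.

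\section{Proof of Proposition \ref{PA}}\label{S6}

We write $\|\cdot\|_{\ell^3}$ for the $\ell^3$ norm of the entries of a matrix, or of a list of matrices. The standard basis of $\C^N$ is $(e_a)$.

\subsection{An estimate for Gaussian entries}

\begin{lem}\label{l3}
Let $R=R(\eps\zeta)$ and $M=R(1-GR)^{-1}$. Then $\PP(\|M\|_{\ell^3}>\eps^{1/10})\leq C\eps^{1/12}$, uniformly for $\zeta$ in compact sets.
\end{lem}

\begin{proof}
Fix $b\in\C^N$ and let $\beta=|Rb|$. If $\beta=0$ then $Mb=0$, so assume $\beta>0$. Put
\[
w=(1-GR)^{-1}b,\qquad t=|Mb|>0,\qquad u=(w-b)/t,\qquad v=R(u+b/t).
\]
Then $|v|=1$, $Gv=u$ and $Mb=Rb+tRu$. The affine equation $w-GRw=b$ has real Jacobian $|f|^2$, where $f=\det(1-GR)$. By the area formula, $w$ has density
\[
(\pi t^2)^{-N}\e^{-|w-b|^2/t^2}\mathcal J,\qquad\mathcal J=\E\big[|f|^2\,\big|\,Gv=u\big],\quad t=|Rw| .
\]
Equivalently, $(t,u)$ has law $t^{-2}\mathcal J\,\mu_{\eps\zeta,b/t}(du)\,d(t^2)$.

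In \eqref{cond} we now have
\[
1-v^*Ru=\frac{v^*Rb}t,\qquad\widetilde R=(1-vv^*)\Big(R-\frac{Rb\,v^*R}{v^*Rb}\Big).
\]
For vectors $x,y$ one has $\|{\wedge^j}(R-xy^*)\|_2\leq\|{\wedge^j}R\|_2+|x||y|\,\|{\wedge^{j-1}}R\|_2$. So \eqref{L2} and \eqref{sums} give
\begin{equation}\label{J}
\mathcal J\leq Ct^{-2}\big(\eps^{-1}|v^*Rb|^2+\eps^{-2}\beta^2|R^*v|^2\big)\leq C'\eps^{-2}\beta^2t^{-2}.
\end{equation}

\emph{The Hilbert--Schmidt norm.} Let $t\geq\beta\eps^{-1/2}$. Since $\|R\|\leq\eps^{1/2}$,
\[
|v^*Rb|\leq|b^*R^*Ru|+\beta\eps^{1/2},\qquad|R^*v|\leq|R^*Ru|+\eps .
\]
Here $\|b^*R^*R\|_2\leq\beta\eps^{1/2}$ and $\|R^*R\|_2\leq2\eps$. By \eqref{expo} and the first bound in \eqref{J}, we get $\int\mathcal J\,d\mu_{\eps\zeta,b/t}\leq C\beta^2/(\eps t^2)$. Integrating in $t$,
\[
\PP(|Mb|>t)\leq\frac{C|Rb|^2}{\eps t^2}.
\]
This is trivially true for smaller $t$ as well. Now let $b$ be a standard Gaussian vector independent of $G$. Given $M$, we have $|Mb|\geq\|M\|_2/2$ with probability at least $1/C$, by the Paley--Zygmund inequality. Therefore
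\begin{equation}\label{HS}
\PP(\|M\|_2>t)\leq\frac C{\eps t^2}.
\end{equation}

\emph{The entries.} Put $x_a=|R^*e_a|$ and $y_b=|Re_b|$, and apply the law of $(t,u)$ to the vector $e_b$. We use the last bound in \eqref{J} together with \eqref{expo}. When $t\leq\beta/\Lambda$, the support of $\mu_{\eps\zeta,e_b/t}$ lies in $\{|Ru|\geq\beta/t-1\}$, so its mass is at most $C\eps^{-1}\e^{-c\beta^2/t^2}$. Hence $\PP(t\leq\beta/\Lambda)=\mO(h^\infty)$. Likewise, the event that $t>\beta/\Lambda$ and $|e_a^*Ru|>\Lambda x_a$ has probability $\mO(h^\infty)$.

The same argument applies to the transpose of $M$. So with probability $1-\mO(h^\infty)$, for all $a$ and $b$,
\[
|M_{ab}-R_{ab}|\leq\Lambda x_a|Me_b|,\qquad|M_{ab}-R_{ab}|\leq\Lambda y_b|M^*e_a| .
\]
Taking the $\ell^2$ norm in $a$ of the second inequality gives $|Me_b|\leq y_b(1+\Lambda\|M\|_2)$. Inserting this in the first,
\[
\|M\|_{\ell^3}\leq\|R\|_{\ell^3}+\Lambda(1+\Lambda\|M\|_2)\|x\|_{\ell^3}\|y\|_{\ell^3}.
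\]
We have $\sum x_a^3\leq(\sum x_a^2)^{1/2}(\sum x_a^4)^{1/2}\leq\|R\|_2\|R\|_4^2\leq C\eps$, and the same for $y$. Also $\|R\|_{\ell^3}^3\leq\|R\|\|R\|_2^2\leq C\eps^{1/2}$. By \eqref{HS} with $t=\eps^{-13/24}$, we get $\|M\|_{\ell^3}\leq C\Lambda^2\eps^{1/8}$ outside an event of probability $\mO(\eps^{1/12})$.
\end{proof}

\subsection{Comparison}
Let $R_1,\dots,R_J$ be $N\times N$ matrices, with $N\leq h^{-C}$. For $Y\in\C^{N\times N}$ put $M_j=R_j(1-YR_j)^{-1}$ and $\bM(Y)=(M_j)_{j\leq J}$. Let $\Phi:\R^J\to[0,1]$ have its first three differentials bounded by a constant, with respect to the sup norm on $\R^J$. Set
\[
\Psi(Y)=\Phi\big((\ln|\det(1-YR_j)|)_{j\leq J}\big).
\]
If one of the determinants vanishes, we set $\Psi(Y)=0$ and $\|\bM(Y)\|_{\ell^3}=\infty$.

\begin{lem}\label{comp}
Let $X$ satisfy Hypothesis \ref{H2}, and let $0<\tau\leq h^c$ for a fixed $c>0$. Then, uniformly in $J$ and in the $R_j$,
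\[
\E\Psi(X)\geq\E\Psi(G)-\PP(\|\bM(G)\|_{\ell^3}>\tau)-C\tau^3-\mO(h^\infty).
\]
\end{lem}

\begin{proof}
Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[8,\infty]$. Put $\widetilde\Psi=\chi(\tau^{-3}\|\bM\|_{\ell^3}^3)\Psi$. It suffices to show that $\E\widetilde\Psi(X)\geq\E\widetilde\Psi(G)-C\tau^3-\mO(h^\infty)$.

\emph{Changing one entry.} Adding $g\,e_ae_b^*$ to $Y$ multiplies the $j$th determinant by $1-g\,e_b^*M_je_a$. It replaces $M_j$ by
\begin{equation}\label{SM}
M_j+\frac g{1-g\,e_b^*M_je_a}\,M_je_ae_b^*M_j .
\end{equation}
Define $\omega_{ab}(Y)\geq0$ by
\[
\omega_{ab}^3=\sum_j\big(|e_b^*M_je_a|^3+\tau^{-3}\|M_je_ae_b^*M_j\|_{\ell^3}^3\big).
\]
The key point is the identity $\sum_{a,b}\|Me_ae_b^*M\|_{\ell^3}^3=\|M\|_{\ell^3}^6$. It shows that
\begin{equation}\label{om}
\sum_{a,b}\omega_{ab}(Y)^3\leq C\tau^3\qquad\text{if }\|\bM(Y)\|_{\ell^3}\leq4\tau .
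\end{equation}
If $|g|\omega_{ab}\leq1/4$, then \eqref{SM} changes $\bM$ by at most $\tau/3$ in $\ell^3$, and changes $\omega_{ab}$ by a bounded factor. On this disc, the $i$th derivatives in $g$ of $\bM/\tau$, measured in $\ell^3$, and of each $\ln|\det|$ are $\mO(\omega_{ab}^i)$.

Suppose first that $\|\bM(Y)\|_{\ell^3}\leq3\tau$. By H\"older's inequality, the function $\chi(\|\cdot\|_{\ell^3}^3)$ on $\ell^3$ has bounded first and second differentials, and the second is Lipschitz, with constants independent of the dimension. So $\widetilde\Psi(Y+ge_ae_b^*)$ differs from its Taylor polynomial of degree two in $(g,\bar g)$ by $\mO(|g|^3\omega_{ab}^3)$. This holds first for $|g|\omega_{ab}\leq1/4$, and then for all $g$ because $\widetilde\Psi$ is bounded. The moments of $X_{ab}$ and $G_{ab}$ agree to order two. Hence
\[
\Delta_{ab}(Y):=\E\widetilde\Psi(Y+X_{ab}e_ae_b^*)-\E\widetilde\Psi(Y+G_{ab}e_ae_b^*)\geq-C\omega_{ab}(Y)^3 .
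\]

Suppose next that $\|\bM(Y)\|_{\ell^3}>3\tau$. Then $\widetilde\Psi(Y+ge_ae_b^*)=0$ for $|g|\leq1/(C\tau)$. Otherwise $\|\bM\|_{\ell^3}<2\tau$ at that matrix, and undoing the change by \eqref{SM} and \eqref{om} would give $\|\bM(Y)\|_{\ell^3}\leq3\tau$. Since $\widetilde\Psi\geq0$,
\[
\Delta_{ab}(Y)\geq-\PP\big(|G_{ab}|>1/(C\tau)\big)=-\mO(h^\infty).
\]
Large entries of $X$ can only increase $\Delta_{ab}$ here, which is why a one-sided bound needs only three moments.

\emph{Interpolation.} Let $X^s$ have independent entries, distributed like $X_{ab}$ with probability $s$ and like $G_{ab}$ with probability $1-s$. Let $Y^{ab}$ be $X^s$ with the entry $(a,b)$ replaced by $0$. Then
\[
\frac d{ds}\E\widetilde\Psi(X^s)=\sum_{a,b}\E\Delta_{ab}(Y^{ab}).
\]
Independently of $Y^{ab}$, we have $|X^s_{ab}|\leq2$ with probability at least $3/4$. Therefore
\[
\E\big[\omega_{ab}(Y^{ab})^3;\ \|\bM(Y^{ab})\|_{\ell^3}\leq3\tau\big]\leq C\,\E\big[\omega_{ab}(X^s)^3;\ \|\bM(X^s)\|_{\ell^3}\leq4\tau\big].
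\]
Sum over $a,b$ using \eqref{om}, and integrate over $s\in[0,1]$.
\end{proof}

\subsection{End of the proof}
Take $J\leq2\Lambda^5$ points $\zeta_j$ in a fixed disc, and let $R_j=R(\eps\zeta_j)$ and $\tau=J^{1/3}\eps^{1/10}$. Apply Lemmas \ref{l3} and \ref{comp} to $\Phi$ and to $1-\Phi$. We obtain, uniformly in the points,
\begin{equation}\label{same}
\E\Psi(X)=\E\Psi(G)+o(1).
\end{equation}

Let $\varphi\in C_0^\infty(D(0,\rho))$ be real, and put $U(\zeta)=\ln|f(\eps\zeta)|$. By \eqref{L2} and \eqref{sums}, $\E|f(\eps\zeta)|^2\leq C/\eps$ for both ensembles. By the mean value and Markov inequalities, $U\leq\Lambda^2$ on $D(0,4\rho)$ with probability $1-o(1)$.

For the Gaussian ensemble $\E U(0)\geq0$, because $s\mapsto\ln|\det(1-sGR(0))|$ is subharmonic and $G$ is invariant under rotations. Also $\E\max(U(0),0)\leq C\Lambda$. So $U(0)\geq1-\Lambda^2$ with probability $1-o(1)$. By \eqref{same} with $J=1$, we get $U(0)\geq-\Lambda^2$ with probability $1-o(1)$ for $X$ too.

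On these events, the Riesz representation of the subharmonic function $U$ gives $\|U\|_{L^2(D(0,\rho))}\leq C\Lambda^2$. Now let $J=\lceil\Lambda^5\rceil$, and let $\zeta_1,\dots,\zeta_J$ be independent and uniform in $D(0,\rho)$, and independent of the matrices. By Chebyshev's inequality, for both ensembles,
\[
\sum_{f(\eps\zeta)=0}\varphi(\zeta)=\frac1{2\pi}\int U\Delta\varphi\,dL=\frac{\rho^2}{2J}\sum_{j=1}^J\Delta\varphi(\zeta_j)U(\zeta_j)+o(1)
\]
in probability. Let $\Theta:\R\to[0,1]$ be smooth with bounded derivatives. Then $\Theta$ of the last sum has the form $\Psi$, with differentials bounded uniformly in $J$. So by \eqref{same}, the sum of $\varphi$ over the zeros has the same limit law for $X$ as for $G$. This holds for every $\varphi$, and Proposition \ref{PA} follows from the Gaussian case.\qed

\section{Proof of the main results}\label{S7}

\begin{proof}[Proof of Theorem \ref{T1}]
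Consider $z\mapsto R(z_h+z/\partial_zF(z_h))$. By Proposition \ref{PR}, it is holomorphic and bounded in Hilbert--Schmidt norm on a disc of fixed radius. It satisfies (A2) with $\eps=\eps_h$, because $\partial_zF=\tr R'R^*$. It satisfies (A3) with $c_0=(n-1)/(2k+2)$, which is positive since $n\geq2$. So it is admissible, and $\eps_h\prec h^{c_0}$. Proposition \ref{PA} gives the convergence. The sizes of $y_h$ and $\partial_zF(z_h)$ are given by Proposition \ref{PR}, since $T\asymp y_h^{1/k}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P0}]
Let $z\in\Omega_h$ violate the stated inequality. By Lemma \ref{KR} and \eqref{aff}, the intensity of eigenvalues at $z$ is at most $\E|f'(z)|^2\int(1+|u|^2)\,d\mu_z$.

Since $F(z)\leq1$ and the resolvent is polynomially bounded, $F\leq1+1/N$ on a disc of radius $h^C$ around $z$. So \eqref{L2} and Cauchy's formula give $\E|f'(z)|^2\leq h^{-C'}$.

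For increasing $\Theta\geq0$ one has $\Theta(s)\e^{-s}\leq\int_s^\infty\Theta(s')\e^{-s'}ds'$. Use this in the radial variable $s=|u|^2$, with $\Theta(s)=(1+s)s^N$. For a standard Gaussian vector $u$ we obtain
\[
\int(1+|u|^2)\,d\mu_z\leq\E\big[|u|^2(1+|u|^2);\ |R(z)u|^2\geq1\big].
\]
The variable $|R(z)u|^2$ has mean $F(z)$ and standard deviation $\|R(z)\|_4^2$. By Bernstein's inequality, it exceeds $1$ with probability at most $C\e^{-\Lambda^2/C}$. So the intensity is $\mO(h^\infty)$, uniformly in such $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Uniformly for $y\geq y_0$, we have $S\asymp\tau^3$ and $|\Ima g'(x_\pm)|\asymp\tau$. The left hand side of \eqref{yh} is $\mO(\delta h^{-2/3})$ where $S=h$, and it is large at $y_0$. So $y_h$ exists. Moreover $\e^{S(y_h)/h}\geq h^{2/3}/(C\delta)\to\infty$. Writing $\tau=\tau(y_h)$, we thus have $\tau^3/h\to\infty$.

Let $z=z_h+h\zeta/(i\tau)$, with $\zeta$ in a compact set. Solving the differential equation gives
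\[
(P_h-z)^{-1}u(x)=\frac{i/h}{1-\e^{2\pi i(z-\langle g\rangle)/h}}\int_{x-2\pi}^x\e^{\frac ih\int_{x'}^x(z-g)}u(x')\,dx' .
\]
The denominator is $1+\mO(\e^{-1/Ch})$. The exponential under the integral has modulus $\e^{\Psi/h}$, where $\Psi(x,x')=\int_{x'}^x(\Ima g-\Ima z)$. The region $\Psi\leq0$ contributes $\mO(\delta/h)=o(1)$ to $\delta(P_h-z)^{-1}$ in Hilbert--Schmidt norm.

Suppose that $\Psi>0$. Since $\Ima z>\langle\Ima g\rangle$, the interval $[x',x]$ meets exactly one translate of the arc $]x_-,x_+[$ associated with $\Ima z$. Translating it to that arc, we get
\[
\Psi\leq S(\Ima z)-c\tau\big((x-x_+)^2+(x'-x_-)^2\big).
\]
So the kernel concentrates at $(x_+,x_-)$ on the scale $(h/\tau)^{1/2}=o(\tau)$. The points $x_\pm$ move with $\zeta$ only by $\mO(h/\tau^2)$, which is smaller than this scale, and $S$ changes by $\mO(h)$. Near $(x_+,x_-)$ the kernel is a function of $x$ times a function of $x'$, and it equals its value at $z_h$ times $\e^{(x-x')\zeta/\tau}=\e^{\zeta+o(1)}$. Laplace's method and \eqref{yh} now give, locally uniformly in $\zeta$,
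\[
\big\|-\delta(P_h-z)^{-1}-\e^\zeta\,(\,\cdot\,|u_-)\,u_+\big\|_2\to0 .
\]
Here $u_\pm$ are unit vectors independent of $\zeta$. They are the solutions of $(P_h-z_h)u=0$ and of $(P_h-z_h)^*u=0$ respectively, cut off smoothly at distance $\tau/4$ from $x_\pm$ and normalized.

These vectors concentrate on the scale $(h/\tau)^{1/2}\to0$. Hence $\|u_\pm\|_{L^1}\to0$ and $\|(hD_x-E+\Rea g(x_\pm))u_\pm\|\to0$. So the vectors $v_\pm=\iota^*u_\pm$ satisfy $|v_\pm|\to1$, their coordinates tend to $0$ uniformly, and $\|R(z)-\e^\zeta v_+v_-^*\|_2\to0$.

Let $s_1$ be the largest singular value of $R(z)$, and let $\beta=o(1)$ be the sum of the squares of the others. Then $j!\,\|{\wedge^j}R\|_2^2\leq js_1^2\beta^{j-1}+\beta^j$. So \eqref{L2} gives
\[
\E\big|f(z)-(1-\e^\zeta\,v_-^*Xv_+)\big|^2\to0 .
\]
By Lyapunov's central limit theorem, $v_-^*Xv_+$ tends in law to $\xi$. By the mean value inequality, $f$ therefore tends in law to $1-\xi\e^\zeta$, as a function of $\zeta$ with the topology of locally uniform convergence. Hurwitz's theorem completes the proof.
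\end{proof}

\end{document}
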